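\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\la{\lambda}
\newcommand\ep{\varepsilon}
\newcommand\om{\omega}
\newcommand\ga{\gamma}
\newcommand\Ga{\Gamma}
\newcommand\ka{\kappa}
\newcommand\AAA{\mathsf A}
\newcommand\CC{\mathsf C}
\newcommand\OO{\mathsf O}
\newcommand\WW{\mathsf W}
\newcommand\RR{\mathsf R}
\newcommand\FF{\mathsf F}
\newcommand\NN{\mathcal N}
\newcommand\DL{\mbox{\sl DL}}
\newcommand\spec{\operatorname{\sf spec}}
\newcommand\sym{\operatorname{\sf sym}}
\newcommand\dist{\operatorname{\sf dist}}
\numberwithin{equation}{section}
\newtheoremstyle{mythm}{9pt}{9pt}{\itshape}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\newtheoremstyle{mydef}{9pt}{9pt}{\normalfont}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\theoremstyle{mythm}
\newtheorem{thm}[equation]{Theorem.}
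\newtheorem{pro}[equation]{Proposition.}
\newtheorem{lem}[equation]{Lemma.}
\newtheorem{cor}[equation]{Corollary.}
\theoremstyle{mydef}
\newtheorem{dfn}[equation]{Definition.}

\begin{document}
\title{\large The shapes of the spectra of Cayley graphs of solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to increasing homeomorphisms of the line, all compact sets
that occur as the spectrum of simple random walk on a Cayley graph of an
infinite solvable, or elementary amenable, group. The only restriction is that
the connected component of the largest point must be a non-degenerate
interval. All these shapes occur on Cayley graphs of one and the same degree.
In particular, the spectrum can be the disjoint union of a Cantor set and a
single interval. The construction places a reversible machine, whose memory is
indexed by a lamplighter group, inside the random walk operator. For every
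infinite amenable group, we show that a spectral gap at distance $\ep$ from $1$
has length $o(\ep)$. This excludes the self-similar Cantor spectra known from
Schreier graphs. On the other hand, we exhibit non-amenable Cayley graphs of
degree $6$ whose spectra contain only arbitrarily short intervals.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Ga$ be an infinite group, generated by a finite set $S=S^{-1}$ that does
not contain the identity. The operator of \emph{simple random walk} (SRW) on
the corresponding Cayley graph is
$$
Pf(x)=\frac1{|S|}\sum_{s\in S}f(xs)\,,\qquad f\in\ell^2(\Ga)\,.
$$
Its spectrum $\spec(P)$ is a compact subset of $[-1,1]$, the support of the
Plancherel (Kesten) measure. We say that two compact subsets of $\R$ have the
same \emph{shape} if an increasing homeomorphism of $\R$ maps one onto the
other. The \emph{top component} of a non-empty compact set is the connected
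component of its maximum.

Which shapes can $\spec(P)$ have? This is among the basic questions listed by
{\sc Grigorchuk and Samarakoon} \cite{GrSa}. Its best known special case asks
whether $\spec(P)$ can be a Cantor set; see \cite[Problem 3]{GrSa}, {\sc Dudko
and Grigorchuk} \cite{DuGr}, and {\sc Grigorchuk, Nagnibeda and P\'erez}
\cite{GNP}. For \emph{Schreier} graphs, Cantor spectra were discovered by
{\sc Bartholdi and Grigorchuk} \cite{BaGr}.

For Cayley graphs, few shapes have been found. The spectrum is an interval for
free groups with free generators, by {\sc Kesten} \cite{Ke}, and for all
torsion-free amenable groups, by {\sc Higson and Kasparov} \cite{HiKa}. It is
also an interval for the lamplighter groups $\Z_q\wr\Z$ with the generators
used by {\sc Grigorchuk and \.Zuk} \cite{GrZu} and {\sc Dicks and Schick}
\cite{DiSc}, although there the Plancherel measure is purely atomic. Two
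intervals occur for the Grigorchuk group \cite{DuGr}, and free products of
finite groups add some isolated points; see the list in \cite{GNP}. {\sc De la
Harpe} \cite{Ha} obtained any finite number of intervals, using graphs of
growing degree. The first example with infinitely many gaps is due to
{\sc Grigorchuk and Simanek} \cite{GrSi}: for suitably weighted generators of
$\Z_2\wr\Z$, the spectrum is an interval together with one convergent sequence
and its limit. We know of no earlier example with uncountably many components.

Here we answer the question completely for solvable groups, and for elementary
amenable groups. The main result, Theorem \ref{main}, is the following.

\medskip
\begin{quote}
\emph{A non-empty compact set $K\subset\R$ has the shape of $\spec(P)$ for a
Cayley graph of an infinite elementary amenable group if and only if its top
component is a non-degenerate interval. The group can then be chosen solvable,
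and the degree of the graph independent of $K$.}
\end{quote}
\medskip

Thus, below one interval, everything is possible: a Cantor set, a countable
compact set of any Cantor--Bendixson rank, or any mixture of points, intervals
and Cantor sets. The graphs have no weights, loops or multiple edges.

Our starting point is the computation of {\sc Bartholdi and Woess}
\cite{BaWo} on the Diestel-Leader graphs $\DL(q,r)$, where $\DL(q,q)$ is a
Cayley graph of $\Z_q\wr\Z$. They split $P$ into finite tridiagonal matrices,
one for each height of a tetrahedron, and obtain the spectrum as the closure of
the set of their eigenvalues. We go in the opposite direction: we prescribe the
tridiagonal matrices and then build the group.

In \S\ref{jacobi} we introduce tridiagonal matrices with a single large
eigenvalue, which can be steered by the diagonal entries. This adapts the
greedy method of {\sc Shearer} \cite{Sh}. In \S\ref{cells} we associate a tree
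of such matrices with a given compact set, and in \S\ref{machine} we construct
a reversible machine that prints their diagonals. In \S\ref{cayley} the machine
is converted into SRW on a solvable group.

The idea of embedding machines in group rings is due to {\sc Grabowski}
\cite{Gr}, following \cite{DiSc} and {\sc Austin} \cite{Au}. Its purpose in
\cite{Gr} is to prescribe the mass of one atom of a spectral measure.
Prescribing the whole spectrum raises a different difficulty. The tapes of the
machine are uniformly random, so a computation can run out of blank memory at
any stage, and each such accident contributes an eigenvalue. A single stray
eigenvalue may spoil the shape. Our machine therefore inspects its memory in
advance. When it finds a defect, it still has time to steer the eigenvalue
exactly into the prescribed set.

In \S\ref{top} we study the top of the spectrum. The necessity of the top
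interval for elementary amenable groups follows from a standard Floquet
argument. For an \emph{arbitrary} infinite amenable group we prove that
$$
\dist\bigl(1-\ep,\spec(P)\bigr)=o(\ep)\qquad\text{as }\ \ep\downarrow0\,,
$$
see Theorem \ref{gaps}. Hence self-similar Cantor sets such as those of
\cite{GNP} are never spectra of amenable Cayley graphs (Corollary \ref{julia}).

We do not decide whether, for some group, the \emph{entire} spectrum is a
Cantor set. In \S\ref{final} we show that among Cayley graphs of degree $6$
there is no positive lower bound for the length of the longest interval in the
spectrum.

\section{Tridiagonal matrices with one large eigenvalue}\label{jacobi}

Our set of \emph{digits} is
$$
D=\{k/256: k\in\Z\,,\ -512\le k<512\}\subset[-2,2]\,.
$$
For a non-empty, finite or infinite word $w=d_0d_1\cdots$ over $D$, let $M_w$
be the symmetric tridiagonal matrix with diagonal $10+d_0,d_1,d_2,\dots$ and
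with all entries next to the diagonal equal to $1$.

Without the summand $10$, this matrix would have norm at most $4$. That summand
is a positive perturbation of rank one, and $10+d_0\ge8$. By the min-max
principle, $M_w$ has an eigenvalue $\la(w)\in[8,14]$ such that
\begin{equation}\label{oneev}
\spec(M_w)\subset[-4,4]\cup\{\la(w)\}\,.
\end{equation}

For a word $w=d_0\cdots d_{n-1}$ of length $|w|=n\ge0$, let $J(w)$ be the set
of all $\la\in[9,11]$ for which there are $r_0,\dots,r_n\in[-1,1]$ with
\begin{equation}\label{remainders}
r_0=\la-10\quad\text{and}\quad r_j=d_j+\frac1{\la-r_{j+1}}\qquad(0\le j<n)\,.
\end{equation}
Since $r_{j+1}=\la-1/(r_j-d_j)$, each $r_j$ is a rational function of $\la$,
determined by $d_0,\dots,d_{j-1}$. For the empty word, $J(w)=[9,11]$.

\begin{lem}\label{steer}
{\rm (a)} If $|w|=n\ge2$ and $\la\in J(w)$, then $|\la(w')-\la|\le2^{-n}$ for
every finite or infinite word $w'$ that begins with $w$.\\[3pt]
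{\rm (b)} Let $|w|\le n$, and let $Z\subset J(w)$ be a point or an interval of
length at most $2^{-9n}$. Then $w$ extends to a word $w'$ of length $n$ with
$Z\subset J(w')$.
\end{lem}

\begin{proof}
(a) Put $\psi_0=1$ and $\psi_{j+1}=\psi_j/(\la-r_{j+1})=(r_j-d_j)\psi_j$ for
$j<n$. Then $0<\psi_j\le8^{-j}$, and
$$
(10+d_0)\psi_0+\psi_1=\la\psi_0\,,\qquad
\psi_{j-1}+d_j\psi_j+\psi_{j+1}=\la\psi_j\quad(0<j<n)\,.
$$
Let $\psi$ be the vector $(\psi_0,\dots,\psi_{n-1})$, extended by zeros. Then
$\|\psi\|\ge1$, while
$$
\|(M_{w'}-\la)\psi\|\le\psi_{n-1}+\psi_n\le2\cdot8^{1-n}\le2^{-n}.
$$
So $\spec(M_{w'})$ has a point within $2^{-n}$ of $\la$. By \eqref{oneev}, this
point is $\la(w')$.

(b) We add one digit at a time. Suppose that $Z\subset J(v)$, where $|v|=j<n$.
On $Z$, the derivatives with respect to $\la$ satisfy $r_0'=1$ and
$r_{i+1}'=1+(\la-r_{i+1})^2\,r_i'$. Hence $|r_j'|+1\le2\cdot144^j$. The
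function $r_j(\la)-1/\la$ takes values in $[-10/9,1]$ on $Z$, and it varies
there by at most $2\cdot2^{8(n-1)}\,2^{-9n}\le2^{-8}$. Thus there is a digit $d$
with
$$
\Bigl|r_j(\la)-\frac1\la-d\Bigr|\le\frac3{512}<\frac1{132}
\le\frac1{\la(\la+1)}\qquad\forall\ \la\in Z\,.
$$
It follows that $1/(\la+1)\le r_j(\la)-d\le1/(\la-1)$ on $Z$, which means that
$Z\subset J(vd)$.
\end{proof}

\section{Cells and programmes}\label{cells}

For $n\ge0$, set
$$
L_n=20^n\,,\qquad \ell_n=2L_n+2\,,\qquad N_n=\ell_0+\dots+\ell_n\,,\qquad
\ep_n=2^{-9N_n}\,.
$$
Since $10\,\ell_n\le\ell_{n+1}\le42L_n$, we have
\begin{equation}\label{growth}
10N_n+4\le N_{n+1}\le47L_n\,.
\end{equation}
Let $Z_0=[10,10+\ep_0]$. By Lemma \ref{steer}(b), we can fix once and for all a
word $w_0$ of length $N_0=4$ with $Z_0\subset J(w_0)$.

We also fix the \emph{input alphabet} $\CC=\Z_2^{1000}$ and a stop sign $\#$.
The elements of $D\cup\{\#\}$ are called \emph{symbols}. If $u$ is a word of
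symbols that starts with a digit, then $\la(u)$ stands for $\la(w)$, where $w$
is the longest initial segment of $u$ without $\#$.

\begin{dfn}\label{programme}
A \emph{programme} assigns to each word $c\in\CC^{L_n}$, $n\ge0$, two words
$\beta(c)$ and $\beta^*(c)$ of $\ell_{n+1}$ symbols each, such that
$\beta^*(c)$ contains $\#$. For an infinite word over $\CC$, let $c_n$ denote
its initial segment of length $L_n$. The \emph{regular outputs} of the
programme are the infinite words
$$
w_0\,\beta(c_0)\,\beta(c_1)\,\beta(c_2)\cdots,
$$
and its \emph{emergency outputs} are the finite words
$$
w_0\,\beta(c_0)\cdots\beta(c_{n-1})\,\beta^*(c_n)\,,\qquad n\ge0\,.
$$
\end{dfn}

The emergency outputs are what the machine will print when its memory is
defective. We now show that they can all be made harmless.

\begin{pro}\label{tree}
Let $A\subset(0,1)$ be non-empty, with closure $\bar A$. There are an
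increasing homeomorphism $h:[0,1]\to Z_0$ and a programme such that

\begin{itemize}
\item[(i)] $\la(u)\in h(\bar A)$ for every regular or emergency output $u$, and
\item[(ii)] the numbers $\la(u)$, where $u$ is a regular output, are dense in
$h(\bar A)$.
\end{itemize}
\end{pro}

\begin{proof}
\underline{Step 1. Subdivision.} We construct recursively \emph{cells} of level
$n$. These are triples $(Y,Z,w)$, where $Y\subset[0,1]$ and $Z\subset Z_0$ are
non-degenerate compact intervals, $w$ is a word of $N_n$ digits, and
$$
Z\subset J(w)\,,\qquad \ep_n/2\le|Z|\le\ep_n\,,\qquad |Y|\le(2/3)^n\,.
$$
The only cell of level $0$ is $([0,1],Z_0,w_0)$. A cell is \emph{live} if the
interior of $Y$ meets $A$.

Let $(Y,Z,w)$ have level $n$. Choose a \emph{marked point} $y$ in the interior
of $Y$, with $y\in A$ if the cell is live. By Lemma \ref{steer}(b), $w$ extends
to a word $w^*$ of length $N_{n+1}-1$ such that $J(w^*)$ contains the midpoint
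of $Z$. By Lemma \ref{steer}(a) and \eqref{growth}, $\la(w^*)$ is within
$\ep_n/8$ of that midpoint. It therefore divides $Z$ into two intervals of
length at least $\ep_n/8\ge2\ep_{n+1}$.

Cut each of these two intervals into at least two pieces, with lengths in
$[\ep_{n+1}/2,\ep_{n+1}]$. Cut the parts of $Y$ to the left and to the right of
$y$ into the same respective numbers of pieces, of length at most $\frac23|Y|$.
The set of isolated points of $A$ is countable, so we can require that no new
cut point other than $y$ is an isolated point of $A$. Pair the pieces $Y'$ of
$Y$ with the pieces $Z'$ of $Z$ from left to right. For each pair, Lemma
\ref{steer}(b) extends $w$ to a word $w'$ of length $N_{n+1}$ with
$Z'\subset J(w')$. The triples $(Y',Z',w')$ are the \emph{children} of our
cell. By \eqref{growth}, their number is at most
\begin{equation}\label{children}
2\ep_n/\ep_{n+1}<2^{423L_n}\,.
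\end{equation}

\underline{Step 2. The homeomorphism.} The endpoints of all the intervals $Y$
are dense in $[0,1]$, and those of all the intervals $Z$ are dense in $Z_0$.
The pairing is an increasing bijection between these two sets. It extends to an
increasing homeomorphism $h:[0,1]\to Z_0$. For every cell,
\begin{equation}\label{marked}
h(y)=\la(w^*)\,.
\end{equation}

The marked points of the live cells are dense in $A$. Indeed, let $a\in A$. If
at every level there is a live cell with $a\in Y$, then $a$ is the limit of the
marked points of these cells. This applies when $a$ is not isolated in $A$,
because each level has finitely many cells. It also applies when $a$ never
becomes a cut point. Finally, an isolated point of $A$ can become a cut point
only as the marked point of a live cell.

\underline{Step 3. The programme.} Put $L_{-1}=0$. We label each word
$c\in\CC^{L_n}$, $n\ge-1$, either with a live cell of level $n+1$ or with the
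word ``stop''. The empty word gets the cell of level $0$.

Suppose that $c'\in\CC^{L_{n-1}}$ is labelled with the cell $(Y,Z,w)$. It has
at least $2^{950L_n}$ extensions $c\in\CC^{L_n}$. By \eqref{children}, we can
label them with the live children of that cell and with ``stop'', using each of
these labels at least once. Define $\beta^*(c)$ and $\beta(c)$ by
$$
w\,\beta^*(c)=w^*\#\,,\qquad
w\,\beta(c)=\begin{cases}w'&\text{if $c$ has label }(Y',Z',w')\,,\\
w^*\#&\text{if $c$ has label ``stop''.}\end{cases}
$$
If $c'$ has label ``stop'', then all its extensions $c$ get the same label, and
$\beta(c)=\beta^*(c)=\#\cdots\#$.

An output $u$ that contains $\#$ begins with $w^*\#$ for some live cell. Then
$\la(u)=h(y)\in h(A)$ by \eqref{marked}. The parent of a live cell is live, so
every live cell arises in this way from a regular output. An output $u$ without
$\#$ begins, for every $n$, with the word $w$ of a live cell of level $n$. For
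that cell $h(y)\in Z\subset J(w)$, whence $|\la(u)-h(y)|\le2^{-N_n}$ by Lemma
\ref{steer}(a). Thus $\la(u)\in h(\bar A)$. Together with Step 2, this proves
(i) and (ii).
\end{proof}

\section{A reversible machine over the lamplighter group}\label{machine}

Let $q=2|\CC|$, and identify $\Z_q$ as a set with $\CC\times\{0,1\}$. The
elements of the lamplighter group $B=\Z_q\wr\Z$ are the pairs $(\eta,k)$, where
$\eta:\Z\to\Z_q$ is finitely supported and $k\in\Z$. The product is
$(\eta,k)(\eta',k')=\bigl(\eta+\eta'(\cdot-k),k+k'\bigr)$. For $a\in\Z_q$, let
$s_a=(\delta_1^a,1)$, where $\delta_1^a$ has value $a$ at $1$ and vanishes
elsewhere. These are the generators that give $\DL(q,q)$. We need only that
\begin{equation}\label{free}
\text{the product }s_{a_1}\cdots s_{a_L}\text{ determines }L
\text{ and }a_1,\dots,a_L\,.
\end{equation}

An \emph{instruction} is a pair consisting of a symbol and one of four
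\emph{commands} $\OO$, $\OO^{-1}$, $\WW$, $\RR$. There are $4100$ instructions.
We fix a map from $\AAA=\Z_2^{13}$ onto the set of instructions, and we
identify each instruction with one of its preimages. In this way every element
of $\AAA$ can be read as an instruction.

The state space of the machine is the compact abelian group
$$
X=\AAA\times\bigl(\AAA^{B\times\Z}\bigr)^3\times\CC^{\Z}\,.
$$
A state $x=(\iota,\om_1,\om_2,\om_3,c)$ consists of the \emph{register}
$\iota$, three \emph{tapes} $\om_i$, and the \emph{input} $c$. We write
$\sym(x)$ for the symbol in the register. We abbreviate $\om[j]=\om(1_B,j)$.

To \emph{advance} a tape by $k$ means to replace it with
$(b,j)\mapsto\om(b,j+k)$, and likewise for the input. To \emph{turn} a tape by
$s\in B$ means to replace it with $(b,j)\mapsto\om(sb,j)$. These operations,
together with the cyclic permutation of the three tapes, generate a group
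$$
Q\cong\bigl((B\times\Z)\wr\Z_3\bigr)\times\Z
$$
of automorphisms of $X$. It is solvable of derived length at most $3$.

Given a \emph{table} $\tau:B\times\Z\to\AAA$, we define four maps $X\to X$.

\begin{itemize}
\item[$\OO$:] Put $f=0$ if $\om_3[0]=\dots=\om_3[801]=0$, and $f=1$ otherwise.
Let $a=(c(0),f)\in\Z_q$. Turn $\om_2$ by $s_a$, advance $\om_3$ by $802$, and
advance $c$ by $1$.
\item[$\WW$:] Replace $\om_2$ with $\om_2+\tau$.
\item[$\RR$:] Replace $(\om_1,\om_2,\om_3)$ with $(\om_2,\om_3,\om_1)$.
\item[$\FF$:] Exchange $\iota$ and $\om_1[0]$, and then advance $\om_1$ by $1$.
\end{itemize}

All four are homeomorphisms. To invert $\OO$, one moves $\om_3$ and $c$ back,
recomputes $a$, and turns $\om_2$ by $s_a^{-1}$.

One step $\Phi$ of the machine consists in executing the command in the
register and then applying $\FF$. No command changes the register, so $\Phi$ is
a homeomorphism of $X$.

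Let $U_1,\dots,U_k$ be the clopen partition of $X$ according to the values of
$\iota$, $\om_1[0]$, $\om_2[0]$, $\om_3[0],\dots,\om_3[801]$ and $c(0)$. It does
not depend on $\tau$. An exchange of two coordinates whose values are known is
a translation. Hence there are affine maps $\ga_i$ with
\begin{equation}\label{affine}
\Phi=\ga_i\ \text{ on }\ U_i\,,\qquad\ga_i\in X\rtimes Q\qquad(i=1,\dots,k)\,.
\end{equation}

Now let a programme be given. For a word $v$ of $\ell_n$ symbols, let
$\langle v\rangle$ be the sequence of instructions whose symbols spell $v$ and
whose commands are
\begin{equation}\label{round}
\underbrace{\OO,\dots,\OO}_{L_n}\,,\ \WW\,,\
\underbrace{\OO^{-1},\dots,\OO^{-1}}_{L_n}\,,\ \RR\,.
\end{equation}
This is the pattern ``compute, write, uncompute'' of {\sc Bennett} \cite{Be}.

We store the programme in the table. Let $n\ge0$ and
$g=s_{a_1}\cdots s_{a_{L_n}}$, where $a_i=(b_i,f_i)\in\CC\times\{0,1\}$. Put
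$$
\bigl(\tau(g^{-1},0),\dots,\tau(g^{-1},\ell_{n+1}-1)\bigr)=
\begin{cases}
\langle\beta(b_1\cdots b_{L_n})\rangle&\text{if all }f_i=0\,,\\
\langle\beta^*(b_1\cdots b_{L_n})\rangle&\text{otherwise.}
\end{cases}
$$
All other values of $\tau$ are $0$. This is well defined by \eqref{free}.

A state is \emph{loaded} with a word $v$ of length $\ell_n$ if
$(\iota,\om_1[0],\dots,\om_1[\ell_n-2])=\langle v\rangle$. It is \emph{cleanly
loaded} with $v$ if in addition $\om_2[j]=0$ for $0\le j<\ell_{n+1}$. Let $X_0$
be the set of states that are cleanly loaded with $w_0$. This clopen set does
not depend on the programme.

\begin{lem}\label{runs}
For $x\in X_0$, the sequence $\sym(x)\,\sym(\Phi x)\,\sym(\Phi^2x)\cdots$
either is a regular output $u$ or begins with an emergency output $u$. In both
cases, $\Phi^jx\notin X_0$ for $0<j<|u|$. Every regular output arises from some
$x\in X_0$.
\end{lem}

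\begin{proof}
Let $x$ be loaded with a word $v$ of length $\ell_n$. We call the next $\ell_n$
steps a \emph{round}. During the round, the instructions of $\langle v\rangle$
pass through the register in order, so the printed symbols spell $v$.

The maps $\OO^{\pm1}$ and $\WW$ involve only $\om_2,\om_3,c$, while $\FF$
involves only $\iota,\om_1$. Thus the first $\ell_n-1$ steps act on
$(\om_2,\om_3,c)$ as $\OO^{-L_n}\WW\,\OO^{L_n}$. Here $\OO^{L_n}$ turns $\om_2$
by $g=s_{a_1}\cdots s_{a_{L_n}}$, where $a_i=(c(i-1),f_i)$. All the $f_i$
vanish if and only if
\begin{equation}\label{blank}
\om_3[j]=0\qquad\text{for }\ 0\le j<802L_n\,.
\end{equation}
After these $\ell_n-1$ steps, $\om_3$ and $c$ are restored, and
$\tau(g^{-1},j)$ has been added to $\om_2[j]$ for every $j$. The last step of
the round makes $\om_2$ the first tape and $\om_3$ the second, and fetches an
instruction from the new first tape.

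Suppose that $x$ was cleanly loaded, and write $c_n=c(0)\cdots c(L_n-1)$. If
\eqref{blank} holds, then $\Phi^{\ell_n}x$ is loaded with $\beta(c_n)$. It is
even cleanly loaded, since $802L_n\ge\ell_{n+2}$. If \eqref{blank} fails, then
$\Phi^{\ell_n}x$ is loaded with $\beta^*(c_n)$, and this word is printed in the
next round. The first assertion follows by induction.

If $\Phi^jx\in X_0$, then the commands from time $j$ up to the next $\RR$ are
$\OO,\WW,\OO^{-1},\RR$. For $j<|u|$ they also form a final segment of
\eqref{round}, where $n$ is the number of the current round. This forces $n=0$
and $j=0$.

Finally, given any input $c$, choose $x\in X_0$ such that all the entries
$\om_i[j]$ with $j\ge0$ vanish, except those that hold the loaded word. Then
\eqref{blank} holds. By the above description, the state after the round again
has this vanishing property. Hence \eqref{blank} holds in every round, and the
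machine prints the regular output that belongs to $c$.
\end{proof}

\section{From the machine to a Cayley graph}\label{cayley}

In this section, elements of a group ring act on $\ell^2$ of the group by left
convolution. Inversion in the group shows that $P$ is unitarily equivalent to
$|S|^{-1}\sum_{s\in S}s$. By decomposition into cosets, the spectrum of an
element of a group ring does not change when the group is enlarged. We also use
Hulanicki's theorem, in the following form \cite[Appendices F and G]{BHV}. If
$H$ is a self-adjoint element of the group ring of an amenable group, then
\begin{equation}\label{hulanicki}
\spec\bigl(\varrho(H)\bigr)\subset\spec(H)\qquad
\text{for every unitary representation }\varrho\,.
\end{equation}

Let $A\subset(0,1)$ be non-empty. Take $h$ and the programme from Proposition
\ref{tree}, and the corresponding machine $\Phi$. Let $\Lambda\le X\rtimes Q$
be generated by the maps $\ga_i$ of \eqref{affine}.

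The characters $\chi$ of $X$ take values $\pm1$. The functions $\pm\chi$ form a
countable abelian group $\NN$ under multiplication. Since $\Lambda$ consists of
affine maps, it acts on $\NN$ by $\varphi\mapsto\varphi\circ\ga^{-1}$. The
group
$$
G=\NN\rtimes\Lambda
$$
is solvable of derived length at most $5$. The constant function $-1$ is a
central involution of $G$, which we denote by $z$. The table is thus recorded
in central commutators, as in the groups of {\sc Hall} \cite{Hall}. We write
$\ell^2_\pm(G)$ for the subspace of $\ell^2(G)$ on which $z$ acts as $\pm1$.

\begin{pro}\label{signed}
There are positive integers $\ka$ and $m$, independent of $A$, and elements
$g_1,\dots,g_m\in G$, such that $H=\sum_i(g_i+g_i^{-1})$ satisfies
$$
h(\bar A)\ \subset\ \ka^{-1}\spec\bigl(H|_{\ell^2_-(G)}\bigr)\ \subset\
[-4,4]\cup h(\bar A)\,.
$$
\end{pro}

\begin{proof}
The characters of $\NN$ that send $z$ to $-1$ are the evaluations at the points
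$x\in X$. By Fourier transform on $\NN$, the representation of $G$ on
$\ell^2_-(G)$ is the direct integral, with respect to Haar measure on $X$, of
the induced representations $\varrho_x$ on $\ell^2(\Lambda)$. They are given by
$$
\varrho_x(\varphi)\delta_\eta=\varphi(\eta x)\,\delta_\eta\,,\qquad
\varrho_x(\ga)\delta_\eta=\delta_{\ga\eta}\qquad
(\varphi\in\NN\,;\ \ga,\eta\in\Lambda)\,.
$$
We use the first formula also for arbitrary locally constant functions
$\varphi$ on $X$.

Define two such functions, $V$ and $e$. Let $V(x)=\sym(x)+10$ on $X_0$ and
$V(x)=\sym(x)$ elsewhere, where $\#$ counts as $0$. Let $e(x)=0$ if $x\in X_0$
or $\sym(x)=\#$, and $e(x)=1$ otherwise. Put
$$
T_x=\tfrac12\varrho_x(V)+\varrho_x(e)\sum_{i=1}^k\varrho_x(\ga_i)\,
\varrho_x(\mathbf 1_{U_i})\quad\text{and}\quad H_x=T_x+T_x^*\,.
$$
The functions $V$, $e$ and $\mathbf 1_{U_i}$ are rational-valued and do not
depend on $A$. By Fourier expansion, each is a finite linear combination of
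elements of $\NN$ with \emph{positive} rational coefficients, since signs can
be absorbed in $\NN$. Multiplying out and clearing denominators, we obtain
$\ka T_x=\sum_{i=1}^m\varrho_x(g_i)$ for all $x$, with $\ka$ and $m$
independent of $A$. Repetitions among the $g_i$ are allowed. Thus
$\varrho_x(H)=\ka H_x$.

We now describe $H_x$. Define the successor of $\eta\in\Lambda$ as
$\eta^+=\ga_i\eta$, where $\eta x\in U_i$. Then $\eta^+x=\Phi(\eta x)$. The map
$\eta\mapsto\eta^+$ is bijective, because the sets $\ga_iU_i$ partition $X$.
The operator $H_x$ has the potential $V(\eta x)$ at $\eta$, and an edge of
weight $1$ between $\eta$ and $\eta^+$ whenever $e(\eta^+x)=1$. It is the direct
sum of its restrictions to the components of this graph, which are paths or
cycles.

On a component that contains no $\eta$ with $\eta x\in X_0$, the norm is at
most $4$. If $\eta x\in X_0$, then $\eta$ is not joined to its predecessor. By
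Lemma \ref{runs}, its component is a path that starts at $\eta$ and follows an
output $u$, ending just before the first $\#$ if there is one. On this path,
$H_x$ is a matrix $M_w$ with $\la(w)=\la(u)$. By \eqref{oneev} and Proposition
\ref{tree}(i), we get $\spec(H_x)\subset[-4,4]\cup h(\bar A)$ for every $x$.
This gives the second inclusion.

For finitely supported $f$, the vector $H_xf$ is a locally constant function of
$x$, and non-empty open subsets of $X$ have positive measure. Using finitely
supported approximate eigenvectors, we see that \emph{each} $\spec(H_x)$ is
contained in the spectrum of the direct integral. The first inclusion now
follows from the last statement of Lemma \ref{runs} and Proposition
\ref{tree}(ii).
\end{proof}

Two tasks remain. We have no control of $H$ on $\ell^2_+(G)$, and $H$ has
multiplicities. We shall arrange that both contribute only to the top interval.

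\begin{thm}\label{realize}
There is an integer $\Delta$ with the following property. Every non-empty
compact set $K\subset\R$ whose top component is a non-degenerate interval has
the shape of the spectrum of SRW on a Cayley graph of degree $\Delta$ of an
infinite solvable group of derived length at most $5$.
\end{thm}

\begin{proof}
Suppose first that $K$ is not an interval. After an increasing affine map, its
top component is $[0,b]$ and $K\subset(-1,b]$. With
$A=-(K\setminus[0,b])\subset(0,1)$, we have $K=(-\bar A)\cup[0,b]$. We apply
Proposition \ref{signed} to this set $A$. Note that $10\ka\le\|H\|\le2m$.

\underline{Step 1. The top interval.} Let $G'=G\times\Z_2\times\Z$, and let $y$
and $t$ generate the last two factors. Put
$$
H'=yH+(1+z)\bigl(3m-5\ka+m(t+t^{-1})\bigr)\,.
$$
This is a self-adjoint sum of $m'=12m-10\ka$ group elements
$u_1,\dots,u_{m'}$.

Where $z$ acts as $-1$, the second summand vanishes. There, the spectrum of
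$H'$ is the union of $\spec(H|_{\ell^2_-(G)})$ and its negative.

Where $z$ acts as $+1$, the two summands act on different tensor factors, so
their spectra add. The spectrum of the first lies in $[-2m,2m]$. It contains
both endpoints, by \eqref{hulanicki} for the trivial representation of
$G/\langle z\rangle$. The spectrum of the second is the interval of length $8m$
centred at $6m-10\ka$. The sum of the two spectra is therefore exactly
$[-10\ka,m']$.

Since $m'\ge50\ka$, this interval contains $[-4\ka,4\ka]$ and $\ka\,h(\bar A)$.
We conclude that
\begin{equation}\label{specH}
\spec(H')=\bigl(-\ka\,h(\bar A)\bigr)\cup[-10\ka,m']\,.
\end{equation}
The map $x\mapsto-\ka\,h(-x)$ is increasing on $[-1,0]$ and sends $0$ to
$-10\ka$. Extend it to a homeomorphism of $\R$ that sends $b$ to $m'$. This
shows that the set \eqref{specH} has the shape of $K$.

\underline{Step 2. Removing the multiplicities.} By Dirichlet's theorem, there
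is a prime $p\equiv2m'+1\pmod{4m'}$ so large that
\begin{equation}\label{prime}
2m'\sqrt p\big/(p-1)\le10\ka/m'\,.
\end{equation}
We choose it independently of $K$. The subgroup of index $2m'$ in the
multiplicative group modulo $p$ has odd order, so it does not contain $-1$.
Hence its cosets can be listed as $\pm F_1,\dots,\pm F_{m'}$. Let
$$
S=\bigl\{(u_i,a)\,,\ (u_i^{-1},-a):\ 1\le i\le m'\,,\ a\in F_i\bigr\}
\subset G'\times\Z_p\,.
$$
The last coordinates of the listed elements are distinct and non-zero. So $S$
is a symmetric set of $\Delta=p-1$ elements, none of which is the identity. The
group $\Ga$ generated by $S$ is solvable of derived length at most $5$. It is
infinite, since $t$ is one of the $u_i$.

Decompose $|S|^{-1}\sum_{s\in S}s$ according to the additive characters $\psi$
of $\Z_p$. The trivial character gives $H'/m'$. For non-trivial $\psi$, each sum
$\sum_{a\in F_i}\psi(a)$ is an average of Gauss sums multiplied by roots of
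unity, and so has modulus at most $\sqrt p$. By \eqref{prime}, the
corresponding operator has norm at most $10\ka/m'$. Its spectrum is thus
contained in that of $H'/m'$. Therefore $\spec(P)=\spec(H')/m'$, which has the
shape of $K$.

If $K$ is an interval, we take $\Ga=\Z$ and $S=\{\pm1,\dots,\pm\Delta/2\}$.
\end{proof}

\section{The top of the spectrum of an amenable group}\label{top}

For a unitary representation $\varrho$ of $\Ga$, we write
$\varrho(P)=|S|^{-1}\sum_{s\in S}\varrho(s)$. The next lemma combines standard
facts; we include the argument.

\begin{lem}\label{floquet}
If $\Ga$ is infinite and elementary amenable, then $\spec(P)$ contains an
interval $[1-\delta,1]$ with $\delta>0$.
\end{lem}

\begin{proof}
Consider the groups in which every infinite, finitely generated subgroup has a
subgroup of finite index that maps onto $\Z$. This class contains the finite and
the abelian groups, and it is closed under extensions and directed unions. By
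{\sc Chou} \cite{Ch}, these two operations produce all elementary amenable
groups from the finite and abelian ones. So there is an epimorphism
$\phi:\Ga_0\to\Z$, where $\Ga_0$ has finite index in $\Ga$.

Let $\varrho_\theta$ be the finite-dimensional representation induced from the
character $e^{i\theta\phi}$ of $\Ga_0$. The largest eigenvalue of
$\varrho_\theta(P)$ is continuous in $\theta$, and it lies in $\spec(P)$ by
\eqref{hulanicki}. It equals $1$ precisely when $\varrho_\theta$ has a non-zero
invariant vector. By Frobenius reciprocity, this holds for $\theta=0$ and fails
for $\theta=\pi$.
\end{proof}

Theorem \ref{realize} and Lemma \ref{floquet} together give the classification.

\begin{thm}\label{main}
For a non-empty compact set $K\subset\R$, the following are equivalent.

\begin{itemize}
\item[(i)] The top component of $K$ is a non-degenerate interval.
\item[(ii)] $K$ has the shape of the spectrum of SRW on a Cayley graph of
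degree $\Delta$ of an infinite solvable group of derived length at most $5$.
\item[(iii)] $K$ has the shape of the spectrum of SRW on a Cayley graph of an
infinite elementary amenable group.
\end{itemize}
\end{thm}

\begin{cor}\label{cantor}
There is a Cayley graph of a solvable group on which the spectrum of SRW is the
disjoint union of a Cantor set and one interval.
\end{cor}

The proof of Lemma \ref{floquet} does not apply to amenable torsion groups, nor
to amenable simple groups. For all amenable groups we have the following
substitute. The characters $e^{i\theta\phi}$ are replaced by Gaussian
representations built from a harmonic cocycle. Our use of ergodicity is close
in spirit to the central limit theorem of {\sc Erschler and Ozawa} \cite{ErOz}.

\begin{thm}\label{gaps}
On every Cayley graph of an infinite amenable group,
$$
\lim_{\ep\downarrow0}\ \frac{\dist\bigl(1-\ep,\spec(P)\bigr)}{\ep}=0\,.
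$$
\end{thm}

\begin{proof}
The group $\Ga$ does not have property (T). By a theorem of {\sc Mok} \cite{Mo}
and {\sc Korevaar and Schoen} \cite{KoSc}, see also {\sc Ozawa} \cite{Oz}, it
therefore has a non-zero harmonic cocycle. That is, there are an orthogonal
representation $\sigma$ on a separable real Hilbert space $\mathcal H$ and a
non-zero map $b:\Ga\to\mathcal H$ with
$$
b(gg')=b(g)+\sigma(g)b(g')\quad\text{and}\quad\sum_{s\in S}b(s)=0\,.
$$
The Gaussian construction \cite[Appendix A.7]{BHV} provides a probability space
$\Omega$ with a measure-preserving action of $\Ga$. It also provides centred
Gaussian variables $\xi_v$ of variance $\|v\|^2$, linear in $v\in\mathcal H$,
such that the Koopman operators satisfy $U_g\xi_v=\xi_{\sigma(g)v}$. For
$t\in\R$, the formula
$$
\varrho_t(g)f=\exp(it\,\xi_{b(g)})\,U_gf
$$
defines a unitary representation on $L^2(\Omega)$. Write $P_t=\varrho_t(P)$.

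Let $\Theta=|S|^{-1}\sum_s\xi_{b(s)}^2$, and let $\bar\Theta$ be its
conditional expectation with respect to the invariant sets. Since $\bar\Theta$
has positive mean, its essential range contains a number $c>0$. Given
$\delta>0$, let $f$ be the indicator function of the invariant set
$\{|\bar\Theta-c|<\delta\}$, normalized in $L^2(\Omega)$.

The function $(\Theta-\bar\Theta)f$ is orthogonal to the invariant functions,
which form the kernel of $I-P_0$. So it lies in the closure of the range of
$I-P_0$. Consequently there are $u,r\in L^2(\Omega)$ with
$$
\Theta f=cf+(I-P_0)u+r\quad\text{and}\quad\|r\|\le2\delta\,.
$$
In the Taylor expansion of $P_tf$, the linear term vanishes because $b$ is
harmonic. As $f$ is bounded and Gaussian variables have all moments,
$P_tf=f-\frac{t^2}2\Theta f+O(|t|^3)$ in $L^2(\Omega)$. Also, $P_tu\to P_0u$ as
$t\to0$. For $f_t=f-\frac{t^2}2u$ we obtain
$$
P_tf_t=f-\frac{t^2}2\,(cf+u+r)+o(t^2)
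=\Bigl(1-\frac{ct^2}2\Bigr)f_t-\frac{t^2}2\,r+o(t^2)\,.
$$
Put $\ep=ct^2/2$. Since $\|f_t\|\to1$, the distance from $1-\ep$ to
$\spec(P_t)$ is at most $\bigl(2\delta/c+o(1)\bigr)\ep$. By \eqref{hulanicki},
the same holds for $\spec(P)$. Finally, $\delta$ was arbitrary and $c$ does not
depend on it.
\end{proof}

\begin{cor}\label{julia}
Let $\Ga$ be infinite and amenable. Let $R$ be real analytic near $1$, with
$R(1)=1$ and $R'(1)>1$. If $R$ maps all points of $\spec(P)$ sufficiently close
to $1$ into $\spec(P)$, then $\spec(P)$ contains an interval $[1-\delta,1]$ with
$\delta>0$.
\end{cor}

\begin{proof}
Otherwise there are gaps of $\spec(P)$ in $(-\infty,1)$ arbitrarily close to
$1$. Take one in a small neighbourhood of $1$ on which $R$ is analytically
conjugate to its linear part. Its images under the iterates of the local
inverse of $R$ also miss $\spec(P)$. They tend to $1$, and their lengths are
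comparable to their distances from $1$. This contradicts Theorem \ref{gaps}.
\end{proof}

For example, the spinal groups of \cite{GNP} acting on the $d$-ary tree with
$d\ge3$ are amenable; they include the Fabrykowski--Gupta group. The spectra of
their Schreier graphs, computed in \cite{GNP}, are nowhere dense. Near $1$,
they are invariant under a conjugate of $x\mapsto x^2-d(d-1)$ at its repelling
fixed point $d$. Hence the spectrum of the Cayley graph is strictly larger than
that of the Schreier graphs. For $d=2$, the two spectra coincide \cite{GNP}.

\section{Final observations}\label{final}

{\bf A. The Plancherel measure.}
In the examples constructed in \S\ref{cayley}, the Plancherel measure is purely
atomic outside the top interval. Indeed, $\Phi$ preserves Haar measure by
\eqref{affine}, and the measure of the event \eqref{blank} tends to $0$ as
$n\to\infty$. So almost every run from $X_0$ prints a stop sign. By the proof of
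Proposition \ref{signed}, for almost every $x$ the part of $H_x$ outside
$[-4,4]$ is then diagonalizable, with eigenvalues in the countable set
$\{\la(w):w\text{ finite}\}$.

\medskip

{\bf B. Short intervals in bounded degree.}
Without amenability, one can open gaps everywhere in the spectrum of
$\DL(3,3)$ by dropping the long relations of the lamplighter group. For
$n\ge1$, let
$$
\Ga_n=\bigl\langle a,t\ \big|\ a^3=1\,,\ [a,t^iat^{-i}]=1\ \ (0<i<n)\bigr\rangle\,,
\qquad S=\{t,at,a^2t\}^{\pm1}.
$$
These Cayley graphs have degree $6$ and converge to $\DL(3,3)$.

\begin{pro}\label{short}
The spectrum of SRW on $\Ga_n$ contains no interval of length greater than
$\pi/(n+1)$.
\end{pro}

\begin{proof}
Let $a_i=t^iat^{-i}$, and let $p_i=(1+a_i+a_i^2)/3$ be the projection onto the
$a_i$-invariant vectors in $\ell^2(\Ga_n)$. The subgroup generated by all $a_i$
has only the relations $a_i^3=1$ and $[a_i,a_j]=1$ for $|i-j|<n$. So
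$\langle a_0,a_n\rangle=\Z_3*\Z_3$ is non-amenable, and
$\vartheta=\|p_0p_n\|<1$. We may take $2P=T+T^*$, where $T=p_0t$.

Let $V_0$ be the space of vectors fixed by $a_{-n},\dots,a_{-1}$, and let
$V_k=t^kV_0$. Then $T=t$ on $V_0,\dots,V_{n-1}$, and $T^*=t^{-1}$ on
$V_1,\dots,V_n$. The commutation relations give $TV_n\subset V_n$ and
$T^*V_0\subset V_0$. The operator $C=t^{-n}Tt^n=p_{-n}t$ on $V_0$ has norm at
most $\vartheta$. For $f,g\in V_0$ we have
$\langle Cf,g\rangle=\langle tf,g\rangle=\langle Tf,g\rangle$, so that
$C^*=T^*|_{V_0}$.

Define $W:V_0^{n+1}\to\ell^2(\Ga_n)$ by $W(f_0,\dots,f_n)=\sum_kt^kf_k$. Then
$(T+T^*)W=WM$, where
$$
(Mf)_k=f_{k-1}+f_{k+1}\quad(0\le k\le n)\,,\qquad
f_{-1}=C^*f_0\,,\quad f_{n+1}=Cf_n\,.
$$
For $0\le l\le k\le n$ we have
$\langle t^kf_k,t^lf_l\rangle=\langle T^{k-l}f_k,f_l\rangle
=\langle C^{k-l}f_k,f_l\rangle$. With $g_{n+1}=0$ and $g_k=f_k+Cg_{k+1}$, this
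yields
$$
\|Wf\|^2=\sum_{k=0}^n\bigl(\|g_k\|^2-\|Cg_{k+1}\|^2\bigr)
\ge\frac{1-\vartheta^2}4\,\|f\|^2.
$$
Thus the range $\mathcal V$ of $W$ is closed. It reduces $T$, and on it
$T+T^*$ is similar to $M$.

The powers $T^k=t^kp_{-k}\cdots p_{-1}$ are partial isometries for $k\le n$,
and $T^n=0$ on $\mathcal V^\perp$. By {\sc Halmos and Wallen} \cite{HaWa}, a
nilpotent operator all of whose powers are partial isometries is an orthogonal
sum of truncated shifts. So on $\mathcal V^\perp$, the operator $P$ is a sum of
the tridiagonal matrices of \cite{BaWo} of size at most $n$. It has finite
spectrum there.

Now let $\la=2\cos\frac{j\pi}{n+1}$ with $1\le j\le n$, and consider the
equation $(M-\la)f=v$. The transfer matrix of the recursion
$f_{k+1}=\la f_k-f_{k-1}+v_k$ has $(n+1)$-st power $(-1)^jI$. Hence
$$
(f_n,f_{n+1})=(-1)^j(f_{-1},f_0)+(v',v'')\,,
$$
where $v'$ and $v''$ depend only on $v$. The boundary conditions reduce to
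$(I-CC^*)f_0=(-1)^j(Cv'-v'')$, which has a unique solution. So $M-\la$ is
invertible. It follows that $\spec(P)$ is finite in a neighbourhood of each
point $\cos\frac{j\pi}{n+1}$, $1\le j\le n$. These points cut $[-1,1]$ into
pieces of length at most $\pi/(n+1)$.
\end{proof}

{\bf C. What remains open.}
By Theorem \ref{realize}, the only shapes still in question for Cayley graphs
of infinite groups are those whose top component is a single point. The Cantor
set is one of them. A group that realizes such a shape cannot be elementary
amenable, and if it is amenable, then its gaps must thin out near $1$ as in
Theorem \ref{gaps}. We do not know whether Theorem \ref{main} holds for all
amenable groups.

\end{document}
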